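\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\vv}{\mathsf v}
\newcommand{\uu}{\mathsf u}
\newcommand{\app}{\mathrm{app}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Universality at stable and unstable shocks\\ for compressible Euler with small dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

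\begin{document}
\maketitle

\begin{abstract}
We determine how weak dispersion resolves the first singularity of the isentropic Euler equations in dimension $d\le3$, without symmetry. Near a $C^{\frac1{2m+1}}$ cusp, stable ($m=1$) or unstable ($m\ge2$), solutions of the semiclassical defocusing Schr\"odinger equation are described by a pole-free solution of the $2m$-th member of the Painlev\'e~I hierarchy. The description holds before, at and shortly after the blow-up time. For $m=1$ this proves Dubrovin's universality conjecture for these equations, with the predicted error $\eps^{4/7}$ in mean square. We also prove the conjecture and its analogue for every $m$, with a uniform error, for the generalized KdV, Kawahara and Whitham equations. None of these equations is assumed to be integrable.
\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setup of compressible Euler with small dispersion}

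Our subject is the first singularity of a smooth compressible flow, and what becomes of it in the presence of weak dispersion. On $\R^d$, $d\le3$, the isentropic Euler equations read
\begin{equation}\label{euler}
\p_t\rho+\dv(\rho v)=0,\qquad \p_t(\rho v)+\dv(\rho v\otimes v)+\nabla p(\rho)=0,
\end{equation}
with $p(\rho)=\rho^\gamma/\gamma$, $\gamma>1$, and sound speed $c=\rho^{(\gamma-1)/2}$. Their dispersive counterpart is the defocusing Schr\"odinger equation
\begin{equation}\label{nls}
i\eps\p_t\psi+\tfrac{\eps^2}2\Delta\psi=f(|\psi|^2)\psi,\qquad f(\rho)=\tfrac{\rho^{\gamma-1}-1}{\gamma-1}.
\end{equation}
Indeed, $\rho=|\psi|^2$ and $\Lambda=\eps\,\mathrm{Im}(\bar\psi\nabla\psi)/|\psi|$ solve
\begin{equation}\label{qhd}
\begin{gathered}
\p_t\rho+\dv(\sqrt\rho\Lambda)=0,\\
\p_t(\sqrt\rho\Lambda)+\dv\big(\Lambda\otimes\Lambda+\eps^2\nabla\sqrt\rho\otimes\nabla\sqrt\rho\big)+\nabla p(\rho)=\tfrac{\eps^2}4\nabla\Delta\rho,
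\end{gathered}
\end{equation}
which is \eqref{euler}, with $\Lambda=\sqrt\rho\,v$, when $\eps=0$. Equation \eqref{nls} is known to be integrable only for $d=1$, $\gamma=2$.

We also treat the scalar equations
\begin{equation}\label{scalar}
\p_tu+\p_x\phi(u)+i\eps^{-1}\Omega(-i\eps\p_x)u=0,\qquad x\in\R .
\end{equation}
Here $\phi$ is smooth, $\Omega$ is real and odd, and $|\Omega(\xi)-\Omega_3\xi^3|\le C(|\xi|^5+|\xi|^{N_0})$ for some $\Omega_3\neq0$ and some integer $N_0\ge5$. The generalized KdV, Kawahara and Whitham equations have this form.

\subsection{Brief historical overview}

The breakdown of smooth solutions of conservation laws goes back to Lax \cite{Lax64}. In several dimensions its mechanism was described by Alinhac \cite{Al} and Christodoulou \cite{Ch}, and with vorticity by Luk and Speck \cite{LS}. Buckmaster, Shkoller and Vicol \cite{BSV} identified the stable singularity as a $C^{1/3}$ cusp modelled on a self-similar solution of Burgers' equation. The flow remains regular in coordinates adapted to the acoustic characteristics \cite{Ch,AS,SV}. Buckmaster and Iyer \cite{BI} showed, in azimuthal symmetry, that the first unstable Burgers profile also occurs and produces a $C^{1/5}$ cusp. Neal, Shkoller and Vicol \cite{NSV} obtained every exponent $\frac1{2m+1}$ in one dimension.

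Our starting point is \cite{BI}. We ask whether the universality of these profiles survives in the small region where the effects neglected by Euler take over. For scalar viscous equations we refer to \cite{Il,ChGr}. For dispersion, the expected answer is a Painlev\'e transcendent. Suleimanov \cite{Su} related the Gurevich--Pitaevskii solution of KdV to a fourth order analogue $P_I^2$ of the first Painlev\'e equation. Dubrovin \cite{Du} conjectured that a pole-free solution of $P_I^2$ describes every generic Hamiltonian perturbation of a scalar conservation law near its generic breaking point. The conjecture was extended to systems such as \eqref{nls} with $d=1$ in \cite{DGKM}, and to the generalized KP equations in \cite{DGK}.

Claeys and Vanlessen \cite{CV} constructed the pole-free solution. Claeys and Grava \cite{CG1,CG2} proved the conjecture for KdV and its hierarchy, for a class of analytic data. Claeys \cite{Cl} constructed the pole-free solutions of the higher equations $P_I^{2m}$, which are expected at degenerate breaking points. These works use Riemann--Hilbert problems. All proofs of the conjecture that we know of concern integrable equations in one dimension. For non-integrable equations, the results we know of stop strictly before the breaking time; see \cite{Gr,LZ,AC} for \eqref{nls} and \cite{MR} for generalized KdV.

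\subsection{Stable and unstable profiles for Burgers and KdV}

Fix $m\ge1$ and put $q=2m+1$. For $\sigma\in\R^{q-2}$ let
\[
P(a;\sigma)=a^q+\sum_{j=1}^{q-2}\sigma_ja^j,\qquad \mu(\sigma)=\min_{a\in\R}P_a(a;\sigma).
\]
When $\mu(\sigma)\ge0$, let $\bar U(X;\sigma)$ be the solution of $P(\bar U;\sigma)=X$. Then $\p_{\sigma_j}\bar U+\bar U^j\bar U_X=0$, so $-\bar U$ solves Burgers' equation in the time $-\sigma_1$. If $\sigma_j=0$ for $j\ge2$, this is the self-similar solution with profile $\bar W_m$, where $X=-\bar W_m-\bar W_m^{q}$. The other $2m-2$ parameters are its unstable directions. The profile studied in \cite{BI} is $\bar W_2$.

The dispersive analogue of $U^j$ is the Lenard polynomial $\cL_j$, defined by
\[
\cL_0=1,\qquad \p_X\cL_{j+1}=\tfrac{j+1}{2j+1}\big(3\p_X^3+2U\p_X+U_X\big)\cL_j
\]
with zero constants of integration. Thus
\[
\cL_1=U,\qquad \cL_2=U^2+2U_{XX},\qquad \cL_3=U^3+6UU_{XX}+3U_X^2+\tfrac{18}5U_{XXXX}.
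\]
We use three classical facts \cite{Lax76}. The $\cL_j$ are differential polynomials. Each monomial of $\cL_j-U^j$ has $2i$ derivatives and $j-i$ factors, for some $i\ge1$. Finally, the $\cL_j$ are gradients of conserved functionals of KdV, so that
\begin{equation}\label{lenard}
\mathcal DU=0\ \Longrightarrow\ \mathcal D\cL_j=0,\qquad\text{where }\mathcal D=\p_{\sigma_1}+U\p_X+\p_X^3 .
\end{equation}
In Section \ref{s:U} we construct a real function $U(X;\sigma)$, smooth on all of $\R\times\R^{q-2}$, which approaches $\bar U$ as $\sigma_1\to+\infty$ and solves
\begin{equation}\label{PI}
X=\cL_q+\sum_{j=1}^{q-2}\sigma_j\cL_j,\qquad \p_{\sigma_j}U+\tfrac1{j+1}\p_X\cL_{j+1}=0 .
\end{equation}
The first equation is $P_I^{2m}$. The others are flows of the KdV hierarchy.

\subsection{Rough statement of main theorem}

\begin{theorem}
Let $d\le3$, $\gamma>1$ and $m\ge1$. Suppose that a smooth Euler solution forms a $C^{\frac1{2m+1}}$ cusp at one point, in the sense of Definition \ref{d:pre}. Then near that point every finite energy solution of \eqref{qhd} with the same data is, after rescaling, the function $U$. With $\lambda\sim\eps^{\frac2{4m+3}}$, the profile has amplitude $\lambda$, thickness $\lambda^{2m+1}$, transversal width $\lambda^m$ and duration $\lambda^{2m}$. The mean square error is $O(\lambda^2)$. For \eqref{scalar} the same holds with a uniform error.
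\end{theorem}

The amplitude, thickness and duration are $\eps^{2/7},\eps^{6/7},\eps^{4/7}$ for the stable shock, and $\eps^{2/11},\eps^{10/11},\eps^{8/11}$ for the $C^{1/5}$ shock.

\section{Statement of main theorem}

\subsection{Assumptions on the Euler solution}

Write $x=(x_1,y)$, where $y$ is absent if $d=1$. In the variables $V=(\log\rho,v)$, the system \eqref{euler} is
\[
\p_tV+A(V,\nabla)V=0,\qquad A(V,\xi)=(v\cdot\xi)\,\mathrm{Id}+\begin{pmatrix}0&\xi^T\\c^2\xi&0\end{pmatrix}.
\]

\begin{definition}\label{d:pre}
A solution $V$ forms a \emph{preshock of order $m$} at $(t,x)=(T,0)$ if the following hold.
\begin{enumerate}
\item[(i)] $V$ is smooth on $([0,T]\times\R^d)\setminus\{(T,0)\}$ and vanishes outside a compact set.
\item[(ii)] There are smooth functions $h,\hat V$ of $(t,a,y)$ near the point $*=(T,0,0)$, with $h(*)=0$ and $\hat V_a(*)\neq0$, such that for $t\le T$
\[
V(t,h(t,a,y),y)=\hat V(t,a,y),\qquad h_a\asymp(T-t)+a^{2m}+|y|^2 .
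\]
\end{enumerate}
\end{definition}

No smallness or symmetry is assumed. Condition (ii) is the smooth form of the structure found in the theory of shock formation. With finitely many derivatives, it is established for $m=1$ and an open set of two dimensional data in \cite{SV}, and for all $m$ in one dimension in \cite{NSV}. Smooth examples exist in every case.

\begin{proposition}\label{p:ex}
For all $d\le3$, $\gamma>1$ and $m\ge1$ there are solutions that form a preshock of order $m$, with $v(0)=\nabla\Phi_0$ and $\Phi_0\in C_c^\infty(\R^d)$.
\end{proposition}

The constants in the main theorem are read off from a normal form.

\begin{lemma}\label{l:nf}
Let $V$ form a preshock of order $m$. There are smooth functions $\Gamma(t,y)\in\R$ and $\sigma(t,y)\in\R^{q-2}$, vanishing at $(T,0)$ and constant outside a compact set, such that $H(t,a,y)=\Gamma(t,y)+P(a;\sigma(t,y))$ satisfies
\begin{equation}\label{Ha}
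H_a\asymp a^{2m}+\min(1,T-t+|y|^2)\qquad\text{for }0\le t\le T .
\end{equation}
Moreover, $V(t,H(t,a,y),y)$ is the restriction to $0\le t\le T$ of a smooth, compactly supported function $\tilde V(t,a,y)$, and $\tilde V_a(*)\ne0$.
\end{lemma}

Let $\rho_*,v_*,c_*$ be the values at $*$. Evaluating derivatives at $(T,0)$, put
\[
\omega=-\p_t\sigma_1>0,\qquad n_*=(1,-\nabla_y\Gamma),\qquad \nu=|n_*| .
\]
We show in Section \ref{s:eq} that $\p_t\Gamma(T,0)=v_*\cdot n_*\pm c_*\nu$. After the reflection $(x_1,a)\mapsto(-x_1,-a)$ if necessary, we assume that the sign is $+$. Define
\begin{equation}\label{lambda}
\kappa=\frac{\nu^3}{8c_*\omega},\qquad\lambda=(\kappa\eps^2)^{\frac1{2q+1}} .
\end{equation}
Let $Q(Y)=\frac12\nabla_y^2\sigma_1(Y,Y)$, a positive definite form, and for $m\geq2$ let $\ell(Y)=Y\cdot\nabla_y\sigma_{m+1}$. Define $\Sigma(s,Y)\in\R^{q-2}$ by
\[
\Sigma_1=Q(Y)-\omega s,\qquad\Sigma_{m+1}=\ell(Y)\ \text{ if }m\ge2,\qquad \Sigma_j=0\ \text{ otherwise}.
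\]

\subsection{Initial data assumptions}

The data for \eqref{qhd} are those of the Euler solution: $(\rho,\Lambda)=(\rho_0,\sqrt{\rho_0}\,v_0)$ at $t=0$. Let $F(\rho)=\int_1^\rho f$. A \emph{finite energy solution} is a distributional solution with these data whose energy
\[
\mathcal H(t)=\int\tfrac12|\Lambda|^2+\tfrac{\eps^2}2|\nabla\sqrt\rho|^2+F(\rho)\,dx
\]
satisfies $\mathcal H(t)\le\mathcal H(0)$ for almost every $t$. If $v_0=\nabla\Phi_0$, such a solution is provided by the solution of \eqref{nls} with data $\sqrt{\rho_0}\,e^{i\Phi_0/\eps}$; see \cite{AM,CDS}. The latter is global, for example, when $\gamma=2$ \cite{Ge}; see \cite{Ga} for other nonlinearities. Our estimates use no regularity beyond this definition.

\subsection{Main theorem}

Let $\cV=(\sqrt\rho,\sqrt\rho\,v)$ for the Euler solution, and let $\tilde\cV(t,a,y)$ be the same quantity computed from $\tilde V$. Introduce the variables $(s,X,Y)$ by
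\begin{equation}\label{window}
t=T+\lambda^{2m}s,\qquad y=\lambda^mY,\qquad x_1=\Gamma(t,y)+\lambda^{q}X .
\end{equation}

\begin{theorem}\label{t:main}
Let $d\le3$, $\gamma>1$, $m\ge1$, and let $V$ form a preshock of order $m$. For every $L\geq1$ there are $C,\eps_0>0$ with the following property. Let $\eps\le\eps_0$, and let $\cV^\eps=(\sqrt{\rho^\eps},\Lambda^\eps)$ be any finite energy solution of \eqref{qhd} on $[0,T+L\lambda^{2m}]$. Define $\mathcal R^\eps$ by
\[
\cV^\eps(t,x)=\tilde\cV(t,0,y)+\lambda\,U\big(X;\Sigma(s,Y)\big)\,\tilde\cV_a(*)+\mathcal R^\eps(s,X,Y).
\]
\begin{itemize}
\item[(a)] For almost every $s\in[-L,L]$,
\[
\Big(\int_{|X|,|Y|\le L}|\mathcal R^\eps|^2\,dX\,dY\Big)^{1/2}\le C\lambda^2 .
\]
\item[(b)] If $d=1$, then for the same $s$ the first component of $\mathcal R^\eps$ is at most $C\lambda^{7/4}$ in absolute value on $|X|\le L$.
\item[(c)] For almost every $t\in[0,T]$, $\|\cV^\eps(t)-\cV(t)\|_{L^2(\R^d)}\le C\lambda^{(md+m+3)/2}$.
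\end{itemize}
\end{theorem}

For \eqref{scalar} we may assume $\Omega_3>0$, by reflecting $x$. Let $u_0$ be a Schwartz function. Suppose that $g=\p_x\phi'(u_0)$ has a negative minimum $-1/T$, attained at a single point $\xi_*$, at which $g+1/T$ vanishes to order exactly $2m$. Put
\begin{gather*}
u_*=u_0(\xi_*),\qquad x_*=\xi_*+T\phi'(u_*),\qquad A_*=\big(Tg^{(2m)}(\xi_*)/q!\big)^{1/q},\\
k_*=u_0'(\xi_*)/A_*,\qquad\omega=1/(TA_*),\qquad \kappa=\Omega_3/\omega,\qquad\lambda=(\kappa\eps^2)^{\frac1{2q+1}} .
\end{gather*}

\begin{theorem}\label{t:scalar}
For every $L$ and all small $\eps$, the solution of \eqref{scalar} with data $u_0$ is smooth on $[0,T+L\lambda^{2m}]$. Uniformly for $|s|,|X|\le L$,
\[
u^\eps\big(T+\lambda^{2m}s,\ x_*+\phi'(u_*)\lambda^{2m}s+\lambda^qX\big)=u_*+\lambda k_*\,U(X;-\omega s,0,\dots,0)+O(\lambda^2).
\]
\end{theorem}

\begin{remark}
For $m=1$, Theorem \ref{t:scalar} is the formula conjectured in \cite{Du}. Applying it to KdV and comparing with \cite{CG1} shows that $U$ is then, up to scaling, the solution constructed in \cite{CV}. We do not treat the quasilinear dispersive terms that are also allowed in \cite{Du}. For \eqref{qhd} we do not prove pointwise convergence beyond (b). The solutions of \cite{BI} are singular along a ray, so Definition \ref{d:pre} describes their analogue with an isolated singular point.
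\end{remark}

\subsection{Outline of the argument}

The proof rests on two observations. First, Lemma \ref{l:nf} expresses the Euler solution as a smooth function of $\bar U$. Replacing $\bar U$ by a rescaling of $U$ gives a single approximate solution for all times, with no matching of expansions. This device is modelled on the uniform Airy approximation of oscillatory integrals \cite{CFU}. By \eqref{PI}, its residual consists of explicit dispersive terms, and the largest of them can be cancelled.

Second, no expansion to higher order is needed. In the energy norm, perturbations of a forming shock grow more slowly than $(T-t)^{-1}$, while the response to the residual grows faster. The error is therefore decided at the last moment, where it is smaller than the profile by one power of $\lambda$.

\subsection{Notational conventions}

We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_\infty$ for the supremum norm. In Section \ref{s:U} these are taken in $X$. In Section \ref{s:app} they are taken in $x_1$ at fixed $(t,y)$, unless stated otherwise. Constants in $\les$ and $\asymp$ may depend on the inviscid solution, on $L$ and on the number of derivatives, but not on $\eps$. We write $\alpha_1=\p_{x_1}\alpha$ and $\alpha_{11}=\p_{x_1}^2\alpha$.

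\section{Preliminaries to the analysis}

\subsection{The normal form}

\begin{proof}[Proof of Lemma \ref{l:nf}]
By (ii), $h(T,a,0)$ is a positive multiple of $a^q$ plus $O(a^{q+1})$. We apply the normal form theorem for such functions \cite[Theorem 7.5.13]{Ho}. It gives a smooth local change of variable $\tilde a(t,a,y)$, with $\tilde a(*)=0$ and $\tilde a_a>0$, such that $h=\Gamma+P(\tilde a;\sigma)$. Here $\Gamma(t,y)$ and $\sigma(t,y)$ are smooth and vanish at $(T,0)$.

Since $|a|\les|\tilde a|+|y|+|T-t|$ and conversely, \eqref{Ha} holds near $*$ in the new variable. It then holds for all real values of that variable when $(t,y)$ is near $(T,0)$, because $\sigma$ is small there. Take a cutoff $\chi(t,y)$ supported in this neighbourhood and equal to $1$ near $(T,0)$. Replace $\Gamma$ by $\chi\Gamma$, and $\sigma$ by $\chi\sigma+(1-\chi)(1,0,\dots,0)$. As $P_a$ is affine in $\sigma$, \eqref{Ha} now holds everywhere.

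The function $V(t,H,y)$ is smooth near $*$ by (ii), and elsewhere by (i). We extend it smoothly, with compact support.
\end{proof}

\subsection{Derivation of the equations}\label{s:eq}

Put $n=(1,-\nabla_yH)$ and $\mathcal T=\tilde V_t+A(\tilde V,(0,\nabla_y))\tilde V$. By the chain rule, the Euler equations say that
\begin{equation}\label{N}
\mathcal N:=H_a\mathcal T+\big(A(\tilde V,n)-H_t\big)\tilde V_a
\end{equation}
vanishes for $0\le t\le T$. In particular $\mathcal N$ vanishes to infinite order at $t=T$.

At $*$ we have $H_a=H_{aa}=0$ and $H_{ta}=-\omega$, and \eqref{Ha} gives $\nabla_y\sigma_1=0$. Hence $\tilde V_a(*)$ is an eigenvector of $A(V_*,n_*)$ with eigenvalue $\Gamma_t$. The eigenvalues $v\cdot n$ and $v\cdot n\pm c|n|$ are semisimple of constant multiplicity. Differentiate \eqref{N} in $a$ at $*$ and project on the eigenspace. This shows that the derivative of the eigenvalue in the direction $\tilde V_a(*)$ is $-\omega\neq0$. That derivative vanishes for $v\cdot n$, so the eigenvalue is acoustic. With the sign chosen above and $\mathsf e_\pm=(1,\pm c_*n_*/\nu)$, we obtain
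\begin{equation}\label{eig}
\tilde V_a(*)=k_*\mathsf e_+,\qquad \tfrac{\gamma+1}2\,k_*c_*\nu=-\omega,\qquad \big(A(V_*,n_*)-\Gamma_t\big)\mathsf e_-=-2c_*\nu\,\mathsf e_- .
\end{equation}

Now let $\alpha(t,x)$ be any smooth function, and let $V^0=\tilde V(t,\alpha,y)$. Evaluating $H$, $\tilde V$, $\mathcal T$ and $\mathcal N$ at $a=\alpha$, the chain rule gives
\begin{equation}\label{chain}
\begin{split}
\p_tV^0+A(V^0,\nabla)V^0={}&(1-H_a\alpha_1)\mathcal T+(\alpha_t+H_t\alpha_1)\tilde V_a\\
&+A\big(\tilde V,(0,\nabla_y\alpha+\alpha_1\nabla_yH)\big)\tilde V_a+\alpha_1\mathcal N .
\end{split}
\end{equation}

\subsection{The relative energy}

Relative energies for \eqref{qhd} appear in \cite{LZ,GLT,BGL}. We need the exact coefficients, so we include the computation. Let $r>0$ and $\vv$ be smooth and equal to $1$ and $0$ outside a compact set. Put
\[
D_t=\p_t+\vv\cdot\nabla,\qquad\uu=\tfrac\eps2\nabla\log r,\qquad B=\tfrac12|\uu|^2+\tfrac\eps2\dv\uu .
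\]
The residuals of $(r,\vv)$ are
\[
R_0=D_t\log r+\dv\vv,\qquad R_1=D_t\vv+\nabla f(r)-\nabla B,\qquad R=(R_0,R_1,\eps\nabla R_0).
\]
For a finite energy solution $(\rho,\Lambda)$, let $Z_1=\Lambda-\sqrt\rho\,\vv$ and $Z_2=\eps\nabla\sqrt\rho-\sqrt\rho\,\uu$. Define
\[
E=\int\tfrac12|Z_1|^2+\tfrac12|Z_2|^2+F(\rho|r)\,dx,\qquad F(\rho|r)=F(\rho)-F(r)-f(r)(\rho-r).
\]

\begin{lemma}\label{l:rel}
Let $G(t)$ be the supremum in $x$ of the larger of $|\dv\vv|$ and the operator norm of $\nabla\vv$. For almost every $t$,
\[
E(t)\le E(0)+\int_0^t\Big(\max(2,\gamma-1)\,G+C\|R\|_{L^\infty}\Big)E+C\|R\|_{L^2}\sqrt E\ dt' .
\]
The constant $C$ depends only on $\gamma$ and on upper and lower bounds for $r$.
\end{lemma}

\begin{proof}
Let $W=\eps\nabla\sqrt\rho$, so that $\sqrt\rho\,W=\frac\eps2\nabla\rho$. Expanding the squares,
\[
E=\mathcal H+\int-\sqrt\rho\,\Lambda\cdot\vv+\rho\big(\tfrac12|\vv|^2+B-f(r)\big)+p(r)-p(1)\,dx .
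\]
Test the momentum equation with $\vv$ and the mass equation with $\frac12|\vv|^2+B-f(r)$. Use the definition of $R_1$ to eliminate $\p_t\vv$. Since $\mathcal H(t)\le\mathcal H(0)$, the difference $E(t)-E(0)$ is at most the space-time integral of
\[
-Z_1\otimes Z_1:\nabla\vv-\sqrt\rho\,Z_1\cdot R_1+I_1+I_2,
\]
where
\[
I_1=\p_tp(r)-\rho D_tf(r)-p(\rho)\dv\vv,\qquad I_2=\rho D_tB-W\otimes W:\nabla\vv+\tfrac{\eps^2}4\rho\,\Delta\dv\vv .
\]
From $D_t\log r=R_0-\dv\vv$ and $rf'(r)=p'(r)$ we get
\[
\int I_1=-\int(\gamma-1)F(\rho|r)\dv\vv+(\rho-r)p'(r)R_0 .
\]
The same identity gives $D_t\uu_i=\frac\eps2\p_i(R_0-\dv\vv)-\uu_j\p_i\vv_j$. Hence, with $S=\nabla\vv+\nabla\vv^T$,
\[
D_tB=\tfrac\eps2\uu\cdot\nabla R_0+\tfrac{\eps^2}4\Delta(R_0-\dv\vv)-\tfrac12\uu\cdot S\uu-\tfrac\eps2\dv(S\uu).
\]
One integration by parts yields
\[
\int I_2=-\int Z_2\otimes Z_2:\nabla\vv+\tfrac\eps2\sqrt\rho\,Z_2\cdot\nabla R_0 .
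\]
To bound the terms containing $R$, use $\sqrt\rho\les1+F(\rho|r)^{1/2}$ and $|\rho-r|\les F(\rho|r)^{1/2}+F(\rho|r)$.
\end{proof}

\section{Analysis of the profile $U$}\label{s:U}

Pole-free solutions of \eqref{PI} were obtained in \cite{CV,Cl}. We need bounds that are uniform for large $\sigma$, so we give an independent construction by energy estimates. In this section, for $K\ge1$,
\[
\theta=\max(\mu(\sigma),1)^{\frac1{2m}},\qquad\mathcal P_K=\{\sigma:\ |\sigma_j|\le K\theta^{q-j}\text{ for all }j\}.
\]

\begin{proposition}\label{p:U}
There is a smooth real solution $U$ of \eqref{PI} on $\R\times\R^{q-2}$ with the following bounds on each $\mathcal P_K$. For $j\ge1$,
\begin{equation}\label{Ub}
\|\p_X^jU\|_\infty\les\theta^{1-jq},\qquad\|\p_X^jU\|\les\theta^{1-(j-\frac12)q},\qquad\|U\p_X^jU\|_\infty\les\theta^{2-jq}.
\end{equation}
For $j\ge2$,
\begin{equation}\label{Ub2}
\|U\p_X^jU\|\les\theta^{2-(j-\frac12)q}.
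\end{equation}
Moreover $\|U-X^{1/q}\|_\infty\les\theta$, where $X^{1/q}$ is the real root. Finally,
\begin{equation}\label{wb}
\|\p_X^j(U-\bar U)\|\les\theta^{-(j+\frac32)q}
\end{equation}
for all $j\ge0$ if $\mu\ge1$, and for $j=0$ if $\mu\ge0$.
\end{proposition}

\begin{proof}
Increasing $\sigma_1$ increases $\mu$ by the same amount and preserves $\mathcal P_K\cap\{\mu\ge1\}$. We use $\mu$ as a time variable, running backward. Put $b=\frac q{2m}>1$ and $\varrho=\mu^b+|X|$, and note that $\mu^b=\theta^q$ for $\mu\geq1$.

On $\mathcal P_K\cap\{\mu\ge1\}$ we have $P_a\gtrsim\mu+a^{2m}$. Differentiating $P(\bar U;\sigma)=X$ gives $|\bar U-X^{1/q}|\les\theta$ and
\begin{equation}\label{sym}
0<\bar U_X\le\mu^{-1},\qquad|\p_X^j\bar U|\les\varrho^{\frac1q-j},\qquad|\p_X^j\p_\sigma^\iota\bar U|\les\varrho^{-j}\quad(\iota\ne0).
\end{equation}
We repeatedly use the following consequence of Gr\"onwall's lemma. If $N\ge0$ vanishes at the starting time, then
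\begin{equation}\label{ode}
-N'\le(e_0\mu^{-1}+C\mu^{-2})N+C\mu^{-1-e_1},\quad e_1>e_0\qquad\Longrightarrow\qquad N\les\mu^{-e_1},
\end{equation}
uniformly in the starting time.

\emph{Step 1: large $\mu$.} The function $U=\bar U+w$ solves $\mathcal DU=0$ exactly when
\begin{equation}\label{w}
\p_{\sigma_1}w+\p_X(\bar Uw)+ww_X+w_{XXX}=-\bar U_{XXX}.
\end{equation}
Solve \eqref{w} backward from $w=0$ at $\sigma_1=n$, where $n$ is a large integer. The drift $\bar U$ has bounded derivatives, so the usual energy method applies. It gives a local solution with $w,Xw\in H^\infty$, smooth in $\sigma$, which continues while $\|w_X\|_\infty$ is bounded.

Apply $\p_X^j$ to \eqref{w} and pair with $\p_X^jw$. The third order term drops out. The terms of top order in $\bar Uw$ leave $(j+\frac12)\int\bar U_X(\p_X^jw)^2$. By \eqref{sym} and the standard commutator estimate for $ww_X$,
\begin{equation}\label{en}
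\begin{split}
-\frac d{d\mu}\|\p_X^jw\|\le{}&\Big(\frac{j+\frac12}\mu+C\|w_X\|_\infty\Big)\|\p_X^jw\|\\
&+\frac C\mu\sum_{i<j}\mu^{-(j-i)b}\|\p_X^iw\|+C\mu^{-1-(j+\frac32)b}.
\end{split}
\end{equation}
As long as $\|w_X\|_\infty\le\mu^{-2}$, induction on $j$ and \eqref{ode} give
\begin{equation}\label{w1}
\|\p_X^jw\|\les\mu^{-(j+\frac32)b}.
\end{equation}
Then $\|w_X\|_\infty\les\mu^{-3b}$, which closes the bootstrap for $\mu\ge\mu_1$, with $\mu_1=\mu_1(K)$ independent of $n$.

Next we add the weight $X$. We have $\mathcal D(Xz)=X\mathcal Dz+Uz+3z_{XX}$, and $|U|\le\eta|X|/\mu+C_\eta\theta$ for every $\eta>0$. Take $z=\p_X^jw$, and suppose that \eqref{w2} below is known for smaller $j$. The computation leading to \eqref{en}, together with \eqref{w1}, gives
\[
-\frac d{d\mu}\|X\p_X^jw\|\le\Big(\frac{j+\frac12+\eta}\mu+\frac C{\mu^2}\Big)\|X\p_X^jw\|+C_\eta\,\mu^{-1-(j+\frac12)b}.
\]
Since $b>1$, we can apply \eqref{ode} with $\eta$ small. Thus
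\begin{equation}\label{w2}
\|X\p_X^jw\|\les\mu^{-(j+\frac12)b}.
\end{equation}

A derivative $\dot w=\p_{\sigma_i}w$, $i\ge2$, solves
\[
\p_{\sigma_1}\dot w+\p_X(U\dot w)+\dot w_{XXX}=-\p_X(w\,\p_{\sigma_i}\bar U)-\p_X^3\p_{\sigma_i}\bar U .
\]
The $j$-th derivative of the right side has norm $O(\mu^{-(j+\frac52)b})$. So $\dot w$ satisfies \eqref{en}, and hence \eqref{w1}. The same follows inductively for all derivatives in $\sigma_2,\dots,\sigma_{q-2}$. Letting $n\to\infty$ along a diagonal subsequence, we get one smooth solution that satisfies these bounds on $\mathcal P_K\cap\{\mu\ge\mu_1(K)\}$ for every $K$.

\emph{Step 2: all $\sigma$.} For $(\sigma_2,\dots,\sigma_{q-2})$ in a bounded set, Step 1 defines $U$ for all large $\sigma_1$. We continue it by the KdV equation over an arbitrary bounded range of $\sigma_1$.

For $|X|$ large, $P(a;\sigma)=X$ has a single real root. Let $\tilde U(X;\sigma)$ be a smooth function equal to that root for large $|X|$. Then $z=U-\tilde U$ solves
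\[
\p_{\sigma_1}z+zz_X+z_{XXX}=-\p_X(\tilde Uz)+z_0,
\]
where $z_0$ and $Xz_0$ are bounded in every $H^j$. The left side conserves
\[
J_0=\int z^2,\qquad J_1=\int z_X^2-\tfrac13z^3,\qquad J_2=\int z_{XX}^2-\tfrac53zz_X^2+\tfrac5{36}z^4 .
\]
In the derivative of $J_j$, the function $\tilde U$ appears undifferentiated only as the factor of a total derivative. After an integration by parts, only the bounded derivatives of $\tilde U$ remain. Successively for $j=0,1,2$ we obtain $|\p_{\sigma_1}J_j|\les1+\|z\|_{H^j}^2\les C+J_j$. So $z$ stays bounded in $H^2$. The estimates of Step 1, now with bounded coefficients, control all higher norms of $z$ and $Xz$, and the derivatives in $\sigma$.

The set $\mathcal P_K\cap\{\mu\le\mu_1\}$ is compact. The stated bounds follow on it from the present step, and on the rest of $\mathcal P_K$ from \eqref{sym}, \eqref{w1} and \eqref{w2}.

\emph{Step 3: the equations \eqref{PI}.} Fix $\sigma_2,\dots,\sigma_{q-2}$. We claim that for $z$ with values in $H^\infty$,
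\begin{equation}\label{van}
\p_{\sigma_1}z+\p_X(Uz)+z_{XXX}=0,\quad\|z\|=O(\mu^{-1})\text{ as }\mu\to\infty\qquad\Longrightarrow\qquad z=0 .
\end{equation}
Indeed $|\frac d{d\mu}\|z\||\le\frac12\|U_X\|_\infty\|z\|$, and $\|U_X\|_\infty\le\mu^{-1}+\mu^{-2}$ for large $\mu$. So $\|z(\mu)\|\les(\mu'/\mu)^{1/2}\|z(\mu')\|$, which tends to $0$ as $\mu'\to\infty$.

Put $\sigma_q=1$, $\sigma_{q-1}=0$, and
\begin{align*}
\mathcal S&=X-\sum_j\sigma_j\cL_j=P(\bar U)-P(U)-\sum_j\sigma_j(\cL_j-U^j),\\
\mathcal F_j&=\p_{\sigma_j}U+\tfrac1{j+1}\p_X\cL_{j+1}=\p_{\sigma_j}w+\tfrac1{j+1}\p_X\big[(U^{j+1}-\bar U^{j+1})+(\cL_{j+1}-U^{j+1})\big].
\end{align*}
The second expressions are valid for large $\mu$. By \eqref{lenard} and $\mathcal DX=U=\mathcal D(\sigma_1\cL_1)$, we have $\mathcal D\mathcal S=0$. Therefore $\mathcal S_X$ solves the equation in \eqref{van}. So does $\mathcal F_j$, by \eqref{lenard} and by differentiating $\mathcal DU=0$ in $\sigma_j$.

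We estimate these functions for large $\mu$. In each monomial that contains $w$, the undifferentiated factors are together $O(\varrho)$, so \eqref{w1} and \eqref{w2} apply. Each monomial without $w$ has at least three derivatives and at most $q-1$ factors, so it is $O(\varrho^{-2})$. Hence $\|\mathcal S_X\|+\|\mathcal F_j\|\les\mu^{-3b/2}$. In the same way, using $\tilde U$, both functions lie in $H^\infty$ for every $\sigma$, and $\mathcal S\to0$ as $|X|\to\infty$. By \eqref{van}, $\mathcal S=\mathcal F_j=0$.
\end{proof}

The argument for \eqref{van} also applies to the difference of two solutions of $\mathcal DU=0$ obeying \eqref{wb}. Thus $U$ does not depend on the subsequence.

\section{Estimates for the approximate solution}\label{s:app}

Throughout, $0\le t\le T+L\lambda^{2m}$. We define
\[
\alpha(t,x)=\lambda\,U\Big(\frac{x_1-\Gamma(t,y)}{\lambda^q};\big(\lambda^{j-q}\sigma_j(t,y)\big)_j\Big).
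\]
For $t\le T$ we also put $\bar\alpha=\bar U(x_1-\Gamma;\sigma)$, so that $V=\tilde V(t,\bar\alpha,y)$. From now on
\[
\theta=\max\big(\mu(\sigma(t,y)),\lambda^{2m}\big)^{\frac1{2m}},\qquad\tau=\max(T-t,\lambda^{2m}),\qquad\beta=\tfrac12+\tfrac1{4m}-\tfrac{d-1}4 .
\]
Note that $\beta>0$ because $d\le3$.

\subsection{Estimates for $\alpha$}

We claim that
\begin{equation}\label{theta}
\theta^{2m}\asymp\tau+\min(1,|y|^2),\qquad|\sigma_j|\les\theta^{q-j},\qquad\eps^2\les\theta^{2q+1}\les1 .
\end{equation}
For $t\le T$ the first relation is \eqref{Ha}. The second follows because the polynomial $H_a$ is $O(\theta^{2m})$ on $|a|\le\theta$. For $t>T$, use $\sigma(t,y)=\sigma(T,y)+O(\lambda^{2m})$. The last relation follows from \eqref{lambda}.

The rescaled parameters therefore lie in a fixed $\mathcal P_K$. By scaling, \eqref{Ub} and \eqref{Ub2} hold for $\alpha$ with the present $\theta$. Also $\alpha=(x_1-\Gamma)^{1/q}+O(1)$, and
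\begin{equation}\label{ab}
\|\p_1^j(\alpha-\bar\alpha)\|\les\eps^2\theta^{-(j+\frac32)q}
\end{equation}
for all $j$ if $\mu\ge\lambda^{2m}$, and for $j=0$ if $t\le T$.

\begin{lemma}\label{l:slope}
For every $\eta>0$ there is a function $I(t)\ge0$, with $\int I\,dt\les_\eta1$, such that
\[
\omega\sup_x|\alpha_1(t,x)|\le\frac{1+\eta}\tau+I(t).
\]
\end{lemma}

\begin{proof}
We have $H_a\ge0$ at $t=T$ and $H_{ta}(*)=-\omega$. Away from $*$, $H_a$ is bounded below. Hence there is $\tau_0>0$ such that $\mu\ge\omega(T-t)/(1+\eta)$ for $0\le T-t\le\tau_0$ and all $y$.

Let $L_1=1+(1+\eta)/\omega$. For $L_1\lambda^{2m}\le T-t\le\tau_0$, the bounds $\bar\alpha_1\le1/\mu$ and \eqref{ab} give
\[
\omega|\alpha_1|\le\frac{1+\eta}\tau+C\eps^2\tau^{-\frac{3q}{2m}} .
\]
The time integral of the last term is $O(\eps^2\lambda^{2m-3q})=O(1)$. At all other times we use $|\alpha_1|\les\theta^{-2m}\les1/\tau$, whose integral over those times is bounded.
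\end{proof}

\subsection{A calculus for the error terms}

Let $\cG_k$ be the set of finite sums of expressions
\begin{equation}\label{term}
g(t,\alpha,y,\eps^2\alpha_{11})\ \eps^{2i}\prod_{l=1}^N\p_1^{j_l}\alpha,\qquad i,N\ge0,\quad j_l\ge1,\quad\sum_lj_l\le2i+k,
\end{equation}
with $g$ smooth and independent of $\eps$. The last argument of $g$ is $O(\theta^2)$. We call the sum \emph{localized} if every $g$ is of Schwartz class in its second argument and compactly supported in $y$. For $k\geq1$, the \emph{principal coefficient} $[\mathcal A]$ of $\mathcal A\in\cG_k$ is the value $g(T,0,0,0)$ in the term with $i=0$, $N=1$, $j_1=k$.

The function $\alpha$ satisfies \eqref{PI}, with $\p_X^2$ replaced by $\kappa\eps^2\p_1^2$ in the $\cL_j$. Consequently
\begin{align*}
1-H_a\alpha_1&=\textstyle\sum_j\sigma_j\,\p_1(\cL_j-\alpha^j),\\
\p\alpha+(\p H)\alpha_1&=-\textstyle\sum_j\frac{\p\sigma_j}{j+1}\,\p_1(\cL_{j+1}-\alpha^{j+1}),\qquad\p\in\{\p_t,\nabla_y\}.
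\end{align*}
The right sides belong to $\eps^2\cG_3$. The coefficient of $\eps^2\p_1^3\alpha$ in $\p_1\cL_j$ is a multiple of $\alpha^{j-2}$, and it equals $2\kappa$ for $j=2$. At the point $*$ we have $\sigma=0$, $\p_t\sigma_1=-\omega$ and $\nabla_y\sigma_1=0$. Therefore
\begin{equation}\label{pc}
\big[\eps^{-2}(1-H_a\alpha_1)\big]=0,\quad\big[\eps^{-2}(\alpha_t+H_t\alpha_1)\big]=\omega\kappa,\quad\big[\eps^{-2}(\nabla_y\alpha+\alpha_1\nabla_yH)\big]=0 .
\end{equation}
These identities also show that $\p_t$ and $\nabla$ map $\cG_k$ to $\cG_{k+1}$. For $\mathcal A\in\cG_k$ and $\mathcal A'\in\cG_{k'}$ with $k,k'\ge1$, we have $\mathcal A\mathcal A'\in\cG_{k+k'}$ and
\begin{equation}\label{rules}
[\p_t\mathcal A]=-\Gamma_t(T,0)[\mathcal A],\qquad[\nabla\mathcal A]=[\mathcal A]\,n_*,\qquad[\mathcal A\mathcal A']=0 .
\end{equation}

\begin{lemma}\label{l:size}
Let $\mathcal A\in\cG_k$ be localized, with $k\ge1$. Then
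\[
\big\|\mathcal A-[\mathcal A]\p_1^k\alpha\big\|_\infty\les\theta^{2-kq},\qquad\text{and, if $k\ge2$,}\qquad\big\|\mathcal A-[\mathcal A]\p_1^k\alpha\big\|\les\theta^{2-(k-\frac12)q}.
\]
\end{lemma}

\begin{proof}
Terms with $N=0$ are $O(1)$ in both norms. For $N\ge1$, put $D=\sum j_l$. By \eqref{Ub} and \eqref{theta}, the term \eqref{term} is bounded by
\[
C\theta^{(2q+1)i+N-qD}=C\theta^{i+N-kq}\,\theta^{q(2i+k-D)} .
\]
Placing one factor in $L^2$ multiplies this bound by $\theta^{q/2}$. This suffices unless $i=0$, $N=1$ and $D=k$. In that case $|g-g(T,0,0,0)|\les\theta+|\alpha|$, and we use the bounds on $\alpha\,\p_1^k\alpha$ in \eqref{Ub} and \eqref{Ub2}.
\end{proof}

\subsection{Estimates for the residual}

Let $\chi(a,y)$ be a smooth cutoff equal to $1$ near the origin. Define
\[
V^\app=(\log r,\vv)=\tilde V(t,\alpha,y)+\eps^2\zeta\,\chi(\alpha,y)\,\alpha_{11}\,\mathsf e_-,\qquad\zeta=\frac{\nu^2k_*}{16c_*^2}.
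\]
It is uniformly bounded and has compact support. The second term is a corrector of the kind used in KdV limits of \eqref{nls}; compare \cite{CR}.

\begin{proposition}\label{p:res}
With norms taken over $\R^d$, the residual of $V^\app$ satisfies
\[
\|R\|_{L^2}\les\eps^2\tau^{-2-\beta},\qquad\|R\|_{L^\infty}\les\tau^{-1+\frac1m}.
\]
Moreover, $G\le\frac{2\omega}{\gamma+1}\sup_x|\alpha_1|+C\tau^{-1+\frac1{2m}}$ and $E(0)\les\eps^4$.
\end{proposition}

\begin{proof}
We have $(R_0,R_1)=\p_tV^\app+A(V^\app,\nabla)V^\app-(0,\nabla B)$. The term $\alpha_1\mathcal N$ in \eqref{chain} vanishes for $t\le T$. For $t>T$ it is smaller than every power of $\eps$, together with its derivatives. We drop it. What remains of $\eps^{-2}(R_0,R_1)$ is a localized element of $\cG_3$. Its principal coefficient has three contributions.

By \eqref{chain}, \eqref{pc} and \eqref{eig}, the term $\tilde V(t,\alpha,y)$ contributes $\omega\kappa k_*\mathsf e_+$.

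By \eqref{rules}, the corrector contributes $\zeta(A(V_*,n_*)-\Gamma_t)\mathsf e_-=-2c_*\nu\zeta\,\mathsf e_-$. The change that it causes in the matrix $A$ produces products, whose principal coefficient is zero.

Since $B=\frac{\eps^2}4\Delta\log r+\frac{\eps^2}8|\nabla\log r|^2$, the term $-(0,\nabla B)$ contributes
\[
-\tfrac14k_*\nu^2(0,n_*)=-\frac{k_*\nu^3}{8c_*}(\mathsf e_+-\mathsf e_-).
\]
The three contributions add up to zero by the choice of $\kappa$ and $\zeta$.

Now apply Lemma \ref{l:size} with $k=3$ to $(R_0,R_1)$, and with $k=4$ to $\nabla R_0$. Since $\eps\theta^{-q}\les1$, at fixed $(t,y)$ we get
\[
\|R\|\les\eps^2\theta^{2-\frac52q},\qquad\|R\|_\infty\les\eps^2\theta^{2-3q}\les\theta^{2-2m}.
\]
The bounds over $\R^d$ follow from \eqref{theta} and
\begin{equation}\label{yint}
\int_{\R^{d-1}}(\tau+|y|^2)^{-e}\,dy\les\tau^{-e+\frac{d-1}2}\qquad(e>1).
\end{equation}

Next, Lemma \ref{l:size} with $k=1$ and \eqref{eig} give
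\[
\nabla\vv=-\frac{2\omega}{\gamma+1}\,\alpha_1\,\frac{n_*\otimes n_*}{\nu^2}+O(\theta^{1-2m}),
\]
which proves the bound on $G$. Finally, $\mu\gtrsim1$ at $t=0$. There \eqref{ab} and the identity for $\nabla_y\alpha$ give $V^\app-V=O(\eps^2)$ in $H^1\cap L^\infty$. Thus $E(0)\les\eps^4$.
\end{proof}

\section{Proof of main theorem}

\subsection{The Schr\"odinger--Euler problem}

\begin{proof}[Proof of Theorem \ref{t:main}]
For every $\gamma>1$ we have $\max(2,\gamma-1)<\gamma+1$. Choose $\eta>0$ with $(1+\eta)\max(2,\gamma-1)\le\gamma+1$. Let $\bar E\ge E$ be the right side of the inequality in Lemma \ref{l:rel}. By Lemma \ref{l:slope} and Proposition \ref{p:res},
\[
\frac d{dt}\sqrt{\bar E}\le\Big(\frac1\tau+\tilde I(t)\Big)\sqrt{\bar E}+C\eps^2\tau^{-2-\beta},\qquad\int\tilde I\,dt\les1 .
\]
For $t'\le t$ we have $\exp\int_{t'}^t\tau^{-1}\les\tau(t')/\tau(t)$. Since $\beta>0$,
\begin{equation}\label{E}
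\sqrt{E(t)}\les\frac{\eps^2}{\tau(t)}\Big(1+\int_0^t\tau(t')^{-1-\beta}dt'\Big)\les\eps^2\tau(t)^{-1-\beta}.
\end{equation}
Let $\cV^\app=(\sqrt r,\sqrt r\,\vv)$. We have $(\sqrt{\rho^\eps}-\sqrt r)^2\les F(\rho^\eps|r)$ and $\Lambda^\eps-\sqrt r\,\vv=Z_1+(\sqrt{\rho^\eps}-\sqrt r)\vv$. So $\|\cV^\eps-\cV^\app\|_{L^2}\les\sqrt E$.

(a) For $|s|\le L$ we have $\tau\asymp\lambda^{2m}$, and \eqref{E} becomes
\[
\sqrt E\les\lambda^2\,\lambda^{\frac12(q+m(d-1))}.
\]
The Jacobian of $(X,Y)\mapsto x$ is $\lambda^{q+m(d-1)}$. Hence $\cV^\eps-\cV^\app=O(\lambda^2)$ in $L^2(dX\,dY)$.

It remains to expand $\cV^\app$ for $|s|,|X|,|Y|\le L$. By \eqref{theta}, $\nabla_y\sigma_j(T,0)=0$ for $j\le m$. Taylor's formula then gives
\[
\lambda^{j-q}\sigma_j(t,y)=\Sigma_j(s,Y)+O(\lambda)\qquad\text{for every }j .
\]
So $\alpha=\lambda U(X;\Sigma)+O(\lambda^2)$. The corrector is $O(\lambda^2)$, and $\tilde\cV(t,\alpha,y)=\tilde\cV(t,0,y)+\alpha\tilde\cV_a(*)+O(\lambda^2)$. This proves (a).

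(b) Let $z=\sqrt{\rho^\eps}-\sqrt r$. Then $\eps z_x=Z_2+z\uu$, and $\uu$ is bounded. Therefore
\[
\|z\|_\infty^2\les\|z\|\,\|z_x\|\les E/\eps\les\lambda^{4+q-\frac12(2q+1)}=\lambda^{7/2}.
\]

(c) For $t\le T$, \eqref{ab} and \eqref{Ub} bound $V^\app-V$ by $C\eps^2\theta^{-3q/2}$ in $L^2(dx_1)$. By \eqref{yint},
\[
\|\cV^\app-\cV\|_{L^2}\les\eps^2\tau^{-1-\beta-\frac1{2m}} .
\]
Combine this with \eqref{E} and $\tau\ge\lambda^{2m}$.
\end{proof}

\subsection{Scalar equations}

\begin{proof}[Proof of Theorem \ref{t:scalar}]
Translate so that $x_*=0$. The inviscid solution satisfies Definition \ref{d:pre}(ii) with $h=\xi+t\phi'(u_0(\xi))$ and $a=\xi-\xi_*$. Lemma \ref{l:nf} applies, and $\tilde u$ is now of Schwartz class in $a$. As in Section \ref{s:eq},
\[
\tilde u_a(*)=k_*,\qquad\Gamma_t(T)=\phi'(u_*),\qquad-\p_t\sigma_1(T)=-\phi''(u_*)k_*=\omega .
\]
Define $\alpha$ as before and put $u^\app=\tilde u(t,\alpha)$. Here $\theta^{2m}\asymp\tau$. Let $R$ be the residual of $u^\app$ in \eqref{scalar}.

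First replace the dispersive operator by $-\Omega_3\eps^2\p_x^3$. By \eqref{chain} and \eqref{pc}, the residual is then, up to the negligible term $\alpha_1\mathcal N$, equal to $\eps^2$ times a localized element of $\cG_3$. Its principal coefficient is $(\omega\kappa-\Omega_3)k_*=0$. By Plancherel's theorem, the $j$-th derivative of the error made in this replacement has norm at most
\[
C\eps^4\|\p_x^{j+5}u^\app\|+C\eps^{N_0-1}\|\p_x^{j+N_0}u^\app\| .
\]
Lemma \ref{l:size} and $\eps^2\theta^{-2q}\les\theta$ therefore give
\[
\|\p_x^jR\|\les\tau^{-1}M_j,\qquad M_j:=\eps^2\tau^{-e_j},\qquad e_j=\frac{(j+\frac32)q-1}{2m}>j+\frac32 .
\]

The difference $z=u^\eps-u^\app$ is $O(\eps^2)$ in $H^2$ at $t=0$. It solves
\[
\p_tz+\p_x\big(\phi'(u^\app)z\big)+\p_x\big(\Theta(u^\app,z)z^2\big)+i\eps^{-1}\Omega(-i\eps\p_x)z=-R,
\]
with $\Theta$ smooth. Make the bootstrap assumption $\|\p_x^jz\|\le C_1M_j$ for $j\le2$. It implies $\|z\|_\infty\les C_1\lambda^2$ and $\|z_x\|_\infty\les C_1\lambda/\tau$.

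The dispersive operator is skew-adjoint. By Lemma \ref{l:size}, $\|\p_x^i\phi'(u^\app)\|_\infty\les\theta^{1-iq}$ for $i\geq1$. Lemmas \ref{l:size} and \ref{l:slope}, with $\eta=\frac15$, give the sharper bound $\|\p_x\phi'(u^\app)\|_\infty\le\frac6{5\tau}+\tilde I$, where $\int\tilde I\les1$. In the quadratic term, integrate by parts where all derivatives fall on one factor $z$. Each remaining term contains an extra factor $z$ or $z_x$, and so gains a factor $\lambda$. For $j\le2$ we obtain, as in \eqref{en},
\[
\frac d{dt}\|\p_x^jz\|\le\Big(j+\frac12\Big)\Big(\frac6{5\tau}+\tilde I\Big)\|\p_x^jz\|+\frac C\tau\sum_{i<j}\theta^{-(j-i)q}\|\p_x^iz\|+\big(C+C(C_1)\lambda\big)\frac{M_j}\tau .
\]
For $j\le2$ we have $\frac65(j+\frac12)<e_j$. By induction on $j$, $\|\p_x^jz\|\le C(1+C(C_1)\lambda)M_j$ with $C$ independent of $C_1$. This closes the bootstrap for $C_1$ large and $\eps$ small. The $H^2$ bound continues the smooth solution up to time $T+L\lambda^{2m}$, and $\|z\|_\infty\les\lambda^2$.

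Finally, expand $u^\app$ as in the proof of Theorem \ref{t:main}(a). Use $\tilde u(t,0)=u_*+O(\lambda^{2m})$ and $\Gamma(t)=\phi'(u_*)(t-T)+O(\lambda^{4m})$, and note that $4m\ge q+1$.
\end{proof}

\subsection{Existence of preshocks of every order}

Constructing singular solutions from an analytic unfolded system goes back to \cite{CEHL,Al}. For potential flow, a partial Legendre transform provides such a system.

\begin{proof}[Proof of Proposition \ref{p:ex}]
Place the blow-up time at $t=0$ for now. A potential flow has $v=\nabla\Phi$ and $f(\rho)=-\Phi_t-\frac12|v|^2$. It solves \eqref{euler} if $\mathbf g:\nabla_{t,x}^2\Phi=0$, where $\mathbf g(\xi,\xi)=(\xi_0+v\cdot\xi')^2-c^2|\xi'|^2$ for $\xi=(\xi_0,\xi')$. We look for $\Phi$ in the form
\[
x_1=\Psi_a(t,a,y),\qquad\Phi=ax_1-\Psi(t,a,y).
\]
Then $v=(a,-\nabla_y\Psi)$ and $f(\rho)=\Psi_t-\frac12|v|^2$. With $n=(1,-\nabla_y\Psi_a)$, the equation for $\Phi$ holds, wherever $\Psi_{aa}\ne0$, if
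\begin{equation}\label{Psi}
\Psi_{at}=v\cdot n+\big(c^2|n|^2+\Psi_{aa}\ \mathbf g:\nabla^2_{t,y}\Psi\big)^{1/2}.
\end{equation}

At the origin and at $\Psi=at$, the right side of \eqref{Psi} equals $1$, and its derivatives with respect to the second derivatives of $\Psi$ vanish. So \eqref{Psi} has formal power series solutions $\Psi=at+\cdots$. In each degree at least three, the monomials divisible by $at$ are determined recursively, and the others are free. We choose the free part to be
\[
-\frac{a^{2m+2}}{(2m+1)(2m+2)}-\frac12a^2|y|^2 .
\]
The hypersurface $t+a=0$ is noncharacteristic at the origin. Take Cauchy data on it from a high order truncation of the series. The Cauchy--Kovalevskaya theorem gives an analytic solution that agrees with the series beyond order $2m+2$.

Differentiating \eqref{Psi} in $a$, with $c^2=1+(\gamma-1)f(\rho)$, gives $\Psi_{aat}(0)=\frac{\gamma+1}2$. Hence
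\[
-\Psi_{aa}\asymp|t|+a^{2m}+|y|^2\qquad\text{for }t\le0\text{ near the origin}.
\]
Thus $h(t,a,y)=\Psi_a(t,-a,y)$ defines an Euler solution on a set $\{-\delta\le t\le0,\ |x|\le4\delta\}$. It is smooth except at the origin. It satisfies Definition \ref{d:pre}(ii), since $v_1=-a$ in this parametrization.

Let $\chi\in C_c^\infty(\{|x|<4\delta\})$, with $0\le\chi\le1$, equal $1$ on $|x|\le3\delta$. At time $-T$, take the data $1+\chi(\rho-1)$ and $\nabla(\chi\Phi)$. On $|x|\ge\delta$ they are bounded in every $C^k$, uniformly as $T\to0$. Let $T$ be small. By local existence and finite speed of propagation, the corresponding solution agrees with the local one on $|x|\le2\delta$, and is smooth on $|x|\ge\frac32\delta$ up to time $0$. Translating time by $T$ finishes the proof.
\end{proof}

\end{document}
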